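\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,geometry}
\usepackage[colorlinks=true,linkcolor=black,citecolor=black]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\eps}{\varepsilon}
\newcommand{\bC}{\mathbf{C}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fj}{\mathfrak{j}}
\newcommand{\pl}{\preccurlyeq}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\reg}{reg}
\DeclareMathOperator{\supp}{supp}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

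\title{The Allen-Cahn equation and minimal cones with multiplicity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine which minimal cones occur with multiplicity $k\ge2$ as blow-downs of solutions to $\Delta u+u-u^3=0$ in $\R^{N+1}$, $N\ge3$, with finite Morse index and Euclidean energy growth. The cone must be a hyperplane, it is the only blow-down, and $N+1\ge(2k-1)^2+2$. Conversely, in every such dimension we construct stable solutions whose zero set consists of $k$ entire graphs. Thus two layers first appear in $\R^{11}$, three in $\R^{27}$ and four in $\R^{51}$. No symmetry of the solution and no regularity of the cone is assumed. In particular, a solution asymptotic to a non-flat minimal cone with multiplicity has infinite Morse index.
\end{abstract}
\maketitle

\section{Introduction}

We study the bounded entire solutions of the Allen-Cahn equation
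\begin{equation}\label{AC}
\Delta u-W'(u)=0\quad\text{in }\R^{N+1},\qquad W(s)=\frac{(1-s^2)^2}{4},
\end{equation}
with $N\ge3$. Seen from far away, the zero set of a solution with moderate energy looks like a minimal cone $\bC$, covered a certain number $k$ of times. Our purpose is to find all the pairs $(\bC,k)$ with $k\ge2$ which occur for solutions of finite Morse index.

For $k=1$ there is a rich existence theory. Pacard and Wei \cite{PW} constructed stable solutions asymptotic to minimising cones. Agudelo and Rizzi \cite{AR} treated cones which are asymptotic to a suitably nondegenerate smooth minimal hypersurface, and compared the two Morse indices.

For $k\ge2$ the known examples behave in two different ways. The $k$-ended solutions over the Lawson cones built in \cite{AKR,AR2} have infinite Morse index; see also \cite[Section 3.3]{AR}. On the other hand, Agudelo, del Pino and Wei \cite{ADW} found axially symmetric solutions asymptotic to a double hyperplane, and for $N\ge10$ there are stable ones (see the discussion in \cite{GWW}).\\

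We need some notation. Points are written $x=(y,t)\in\R^N\times\R$. The heteroclinic solution is $g(t)=\tanh(t/\sqrt2)$, and $\sigma=\int_\R(g')^2=2\sqrt2/3$. For a solution $u$ we set
$$e=\tfrac12|\nabla u|^2+W(u),\qquad L_u=-\Delta+W''(u),\qquad \Q_u(\xi)=\int_{\R^{N+1}}|\nabla\xi|^2+W''(u)\xi^2 .$$

\begin{definition}
${\rm Morse}(u)$ is the supremum of the dimensions of the subspaces of $C^\infty_c(\R^{N+1})$ on which $\Q_u$ is negative definite. The solution is stable if ${\rm Morse}(u)=0$.
\end{definition}

We consider nonconstant bounded solutions satisfying the following hypotheses:
\begin{itemize}
\item[(H1)] $\int_{B_R}e\le CR^N$ for all $R\ge1$;
\item[(H2)] there is $R_0$ such that $\Q_u(\xi)\ge0$ for all $\xi\in C_c^\infty(\R^{N+1}\setminus \overline{B_{R_0}})$.
\end{itemize}
Every solution of finite Morse index satisfies (H2).

We recall what is known about their behaviour at infinity. By Modica's monotonicity formula \cite{M2} and the theorem of Hutchinson and Tonegawa \cite{HT}, every sequence $R_m\to\infty$ has a subsequence along which the diffuse interfaces of $u(R_m\,\cdot)$ converge as varifolds to $\sigma$ times a stationary integral cone. The rescaled energy measures converge to its mass. The sets $R_m^{-1}\{|u|\le1/2\}$ converge to its support $\bC$, locally in the Hausdorff distance. By (H2) and the theorem of Tonegawa and Wickramasekera \cite{TW}, $\bC$ is a smooth embedded hypersurface away from the origin and from a closed set of dimension at most $N-7$. A connected stationary $N$-varifold whose singular set is $\mathcal H^{N-2}$-null has connected regular part, by Ilmanen \cite[Theorem A]{I}. Hence $\reg\bC$ is connected and the multiplicity is a constant $k$.

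\begin{definition}
In this situation we say that $k\bC$ is the blow-down of $u$ along $R_m$.
\end{definition}

The multiplicity $k$ is a central issue in the problems around De Giorgi's conjecture. If the blow-down is a hyperplane with $k=1$, then $u$ is one-dimensional, by Wang's extension \cite{W} of Savin's theorem \cite{S}. For stable solutions, however, several layers may converge to the same limit. Wang and Wei \cite{WW1,WW2} showed that their interaction is governed by a Toda system, and obtained second order estimates for $N+1\le10$.

Under (H1), stable solutions in $\R^4$ were classified by Florit-Simon and Serra \cite{FSS}, and those of finite index by Florit-Simon \cite{FS}. Liu, Luo, Wang, Wei, Wei and Wu \cite{L6} then proved rigidity for $4\le N+1\le7$, and multiplicity one for $N+1\le10$. Without growth assumptions, stable solutions are one-dimensional in $\R^3$ \cite{CFFFS,L6a}, and the same result has been announced in $\R^7$ \cite{OAI}. Long and Zou \cite{LZ} show that finite index implies (H1) when $4\le N+1\le9$. In $\R^3$, a solution of positive finite index has at most $2\,{\rm Morse}(u)$ ends \cite{LWWW}.

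To our knowledge, from dimension eleven on no bound for $k$ was known, and neither was a stable solution with $k\ge3$. The following theorem settles the question in all dimensions.

\begin{theorem}\label{main}
Let $N\ge3$ and $k\ge2$.
\begin{enumerate}
\item Let $u$ be a bounded solution of \eqref{AC} satisfying (H1) and (H2), and let $k\bC$ be a blow-down of $u$. Then $\bC$ is a hyperplane, $k\bC$ is the only blow-down of $u$, and
\begin{equation}\label{dim}
N\ge 2+4k(k-1).
\end{equation}
\item Conversely, if \eqref{dim} holds, there is a family $\{u_\eps\}_{\eps\in(0,\eps_0)}$ of stable $O(N)$-invariant solutions of \eqref{AC} satisfying (H1). The zero set of $u_\eps$ consists of $k$ disjoint entire graphs, and its blow-down is $\{t=0\}$ with multiplicity $k$.
\end{enumerate}
\end{theorem}

\begin{remark}\rm
\begin{itemize}
\item Inequality \eqref{dim} is the same as $N+1\ge(2k-1)^2+2$. The case of equality is included in point (2).
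\item In point (1) the cone may be singular, and its uniqueness is a conclusion. We do not assume that the zero set is a union of graphs.
\item The number $4k(k-1)$ is the Hardy threshold for the singular solution of the Toda system. Its fractional counterpart appears in the work of Fazly and Yang \cite{FY} on that system.
\end{itemize}
\end{remark}

The pointwise estimates of \cite{WW2} are not available above dimension ten, and we do not use them. We work with the stress-energy tensor and with integral estimates, which tolerate a small set where the layers merge or fold. The sharp constant comes from a test function built from $\sqrt{2W(u)}$ and $u_t$. Its second variation reduces to averages of the Modica deficit on the layers, and these averages are determined by the mean heights of the layers.

Several ingredients are borrowed. Testing stability with the tilt goes back to Schoen and Simon \cite{SS} and, for \eqref{AC}, to \cite{SZ,FSS}. Truncating the tilt is an idea of Bellettini \cite{B}. Harmonic approximation through the stress-energy tensor follows \cite{W}. A positive Jacobi field was extracted from multiplicity, in dimension three, by Chodosh and Mantoulidis \cite{CM}. Point (2) uses the reduction method of \cite{DKPW,DKW}, as does \cite{ADW} for $k=2$.\\

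The paper is organised as follows. Section 2 contains the facts we need about the Toda system, and Section 3 some consequences of Theorem \ref{main}. In Section 4 we approximate the layers of a general solution by minimal graphs. In Section 5 we construct the solutions $u_\eps$. In Section 6 we prove that they are stable, and then we prove point (1).

\section{Linear theory for the Toda system and examples}

The Toda system for $k$ heights $t_1<\dots<t_k$ on $\R^N$ is
\begin{equation}\label{toda}
\sigma\Delta t_j=16\big(e^{-\sqrt2(t_j-t_{j-1})}-e^{-\sqrt2(t_{j+1}-t_j)}\big),\qquad 1\le j\le k,
\end{equation}
where the terms containing $t_0$ or $t_{k+1}$ are omitted. The threshold \eqref{dim} comes from the next inequality.

\begin{lemma}\label{alg}
For every $\eta\in\R^k$,
$$\sum_{j=1}^{k-1}j(k-j)(\eta_j+\eta_{j+1})^2\le k(k-1)|\eta|^2,$$
with equality for $\eta_j=a_j:=\binom{k-1}{j-1}$.
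\end{lemma}
\begin{proof}
By the Cauchy-Schwarz inequality, $j(k-j)(\eta_j+\eta_{j+1})^2\le k\big((k-j)\eta_j^2+j\eta_{j+1}^2\big)$, with equality if $(k-j)\eta_j=j\eta_{j+1}$. Now sum over $j$.
\end{proof}

In the rest of this section we assume \eqref{dim}, so that $N\ge10$. Let $V$ be the radial solution of $\Delta\log V+2V=0$ in $\R^N$ with $V(0)=1$. By Joseph and Lundgren \cite{JL}, for $N\ge10$ we have
\begin{equation}\label{JL}
|y|^2V(y)<N-2,\qquad \lim_{|y|\to\infty}|y|^2V(y)=N-2 .
\end{equation}
For $\eps>0$ set
$$V_\eps(y)=\eps^2V(\eps y),\qquad \rho(y)=(\eps^{-2}+|y|^2)^{1/2},$$
so that $V_\eps$ is comparable to $\rho^{-2}$. Define $t^0_1,\dots,t_k^0$ by
\begin{equation}\label{t0}
\sum_jt^0_j=0,\qquad 16e^{-\sqrt2(t^0_{j+1}-t^0_j)}=\frac{\sigma}{\sqrt2}\,j(k-j)V_\eps .
\end{equation}
Then $\Delta t_j^0=\sqrt2\,(j-\frac{k+1}2)V_\eps$, so $t^0$ solves \eqref{toda}. Moreover $|\nabla t^0_j|\le C\rho^{-1}$, and $t^0_{j+1}-t_j^0=\sqrt2\log\rho+O(1)$. The linearisation of \eqref{toda} at $t^0$ is $\Delta+V_\eps\mathbf M$, where $\mathbf M$ is the symmetric matrix with $\mathbf Mh\cdot h=\sum j(k-j)(h_{j+1}-h_j)^2$.

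\begin{lemma}\label{lin}
There are $\gamma\in(0,\frac1{12})$ and $C$, independent of $\eps$, and a linear map $\mathbf R$ with the following property. If $S:\R^N\to\R^k$ is radial and continuous and $|S|\le\rho^{-2-\gamma}$, then $h=\mathbf RS$ is a radial solution of $\Delta h+V_\eps\mathbf Mh=S$, and
$$|h|+\rho|\nabla h|+\rho^2|D^2h|\le C\rho^{-\gamma}.$$
\end{lemma}
\begin{proof}
By scaling take $\eps=1$, and diagonalise $\mathbf M\ge0$. For the eigenvalue $0$ take the solution vanishing at infinity. For an eigenvalue $\mu>0$ take the solution with $h(0)=0$. In the variable $s=\log|y|$ it satisfies
$$h''+(N-2)h'+\mu|y|^2Vh=|y|^2S=O(e^{-\gamma s}).$$
By \eqref{JL} the coefficients converge, and both characteristic roots of the limit equation have negative real part. Hence $h,h',h''=O(e^{-\gamma s})$ if $\gamma$ is small.
\end{proof}

\begin{lemma}\label{hardy}
There is $c>0$, independent of $\eps$, such that for all $\eta\in C^1_c(\R^N)$
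$$\int|\nabla\eta|^2-k(k-1)V_\eps\eta^2\ge c\,\eps^{-\gamma}\int\rho^{-\gamma}\big(|\nabla\eta|^2+\rho^{-2}\eta^2\big).$$
\end{lemma}
\begin{proof}
Take $\eps=1$ and write $\eta=|y|^{-(N-2)/2}v(s,\theta)$, with $s=\log|y|$ and $\theta\in\mathbb S^{N-1}$. The left-hand side equals
$$\iint v_s^2+|\nabla_\theta v|^2+\Big(\tfrac{(N-2)^2}4-k(k-1)|y|^2V\Big)v^2\,ds\,d\theta .$$
By \eqref{dim} and \eqref{JL} the last coefficient is positive, and it is bounded below for $s\le0$. By the one-dimensional Hardy inequality, this expression controls $\iint(1+e^s)^{-\gamma}(v^2+v_s^2+|\nabla_\theta v|^2)$, which controls the right-hand side.
\end{proof}

\section{Some applications of Theorem \ref{main}}

\subsection{The largest multiplicity}
Solving \eqref{dim} for $k$ gives the following.

\begin{corollary}
Let $N\ge3$. Among the solutions of \eqref{AC} which satisfy (H1) and have finite Morse index, the largest multiplicity of a blow-down is
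$$\Big\lfloor\frac{1+\sqrt{N-1}}2\Big\rfloor .$$
This value, and every smaller positive one, is attained by a stable solution.
\end{corollary}

So the largest multiplicity is $1$ in dimensions $4$ to $10$, it is $2$ in dimensions $11$ to $26$, and it is $3$ in dimensions $27$ to $50$. The first range recovers the multiplicity one theorem of \cite{L6} by a different proof. The solutions of point (2) are $k$-ended in the sense of \cite{AR}, so in high dimension stable solutions can have any number of ends.

\subsection{Solutions with infinite Morse index}

\begin{corollary}
Let $N\ge3$ and let $u$ be a bounded solution of \eqref{AC} satisfying (H1). Assume that one of its limit varifolds at infinity is not a multiple of a hyperplane, and has multiplicity at least two on a set of positive $\mathcal H^N$-measure. Then $u$ is unstable outside every compact set. In particular ${\rm Morse}(u)=\infty$.
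\end{corollary}
\begin{proof}
Otherwise (H2) holds, and the limit varifold is a blow-down $k\bC$ with $k\ge2$. This contradicts point (1).
\end{proof}

Hence the infinite index found in \cite{AKR,AR2} does not depend on the symmetry, on the cone, or on the way the solutions are constructed.

\section{Analysis of the transition layers}

In this section $u$ is a nonconstant bounded solution satisfying (H1) and (H2), and constants may depend on $u$.

\subsection{Basic inequalities}
We have $|u|<1$, and all derivatives of $u$ are bounded. Set
$$f=f(u)=\frac{1-u^2}{\sqrt2},\quad z=g^{-1}(u),\quad P=\frac{f^2-|\nabla u|^2}2,\quad T=eI-\nabla u\otimes\nabla u,\quad Z=\{|u|\le\tfrac12\}.$$
Modica's inequality \cite{M1} says that $P\ge0$, that is, $|\nabla z|\le1$. The monotonicity formula and (H1) give $\int_{B_r(x)}e\le Cr^N$ for all $x$ and $r$. They also give the reverse inequality, with a smaller constant, for $x\in Z$ and $r\ge1$. We have
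\begin{equation}\label{zeq}
\nabla u=f\nabla z,\qquad 1-|\nabla z|^2=2P/f^2,\qquad\Delta z=-\sqrt2\,u\,(1-|\nabla z|^2),
\end{equation}
so $D^2z$ is bounded. By the maximum principle,
\begin{equation}\label{decay}
e\le f^2\le C\exp(-c\dist(x,Z)).
\end{equation}
The tensor $T$ is divergence free. For every unit vector $\nu$,
$$0\le T\le eI,\qquad {\rm tr}\,T\ge Ne,\qquad T\nabla u=P\nabla u,\qquad T(\nu,\nu)=P+|\nabla u-(\nabla u\cdot\nu)\nu|^2 .$$
We write $T_t=(-u_t\nabla_yu,\,T_{tt})$ for its last row.

Let $v=|\nabla_yu|$. Where $v>0$ we set
$$\cK=|\nabla\nabla_yu|^2-|\nabla v|^2=\sum_\tau|D^2u\,\tau|^2,$$
where $\tau$ runs over an orthonormal basis of the horizontal vectors orthogonal to $\nabla_yu$. Elsewhere we set $\cK=0$. A direct computation gives
\begin{equation}\label{Lf}
L_uf=-2\sqrt2\,P,\qquad L_uv=-\cK/v\quad\text{where }v>0.
\end{equation}

A \emph{$k$-segment} is a segment containing $k+1$ points, in order, at which $u$ takes the values $\pm1/2$ alternately.

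\begin{lemma}\label{basic}
The following hold in any orthonormal coordinates.
\begin{enumerate}
\item For all $x$ and $r\ge1$, $\ \int_{B_r(x)}Pf+\int_{Z\cap B_r(x)}|\nabla P|^{3/2}\le Cr^{N-2}$.
\item Let $0\le\mu\le1$ and $\varphi\in C^1_c$ with $|\varphi|,|\nabla\varphi|\le1$. Then
$$\int_{\{v>2\mu f\}}\cK\varphi^2\le C\int(v-\mu f)_+^2|\nabla\varphi|^2+C\mu\int Pf\varphi^2+C_0,$$
where $C_0=0$ if $\supp\varphi$ does not meet $\overline{B_{R_0}}$.
\item If $|u|\le1-\eta$ and $v>0$, then $|D^2z|\le C_\eta(\sqrt\cK+|\nabla P|+P)$.
\item The union of the $2$-segments of length at most $L$ meets $B_r(x)$, $r\ge1$, in a set of volume at most $C(L)r^{N-2}$.
\end{enumerate}
\end{lemma}
\begin{proof}
Multiplying a test function by a fixed cutoff which vanishes near $\overline{B_{R_0}}$ only adds a constant to the estimates.

(1) By \eqref{Lf}, $\Q_u(f\varphi)=\int f^2|\nabla\varphi|^2-2\sqrt2Pf\varphi^2$, which bounds the first integral. Since all derivatives of $P$ are bounded, interpolation gives $\sup_{B_1(x)}|\nabla P|^{3/2}\le C\int_{B_2(x)}P$. For $x\in Z$ we have $f\ge c$ in $B_2(x)$, and the second bound follows.

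(2) For $\mu>0$ and $\xi=(v-\mu f)_+\le f$, \eqref{Lf} gives
$$\Q_u(\xi\varphi)=\int\xi^2|\nabla\varphi|^2+\varphi^2\xi\,(2\sqrt2\mu P-\cK/v),$$
and $\xi/v\ge1/2$ where $v>2\mu f$. The case $\mu=0$ follows by monotone convergence.

(3) If $|\nabla z|\le1/2$, then $P\ge c_\eta$ and there is nothing to prove. Otherwise the vectors $\tau$ and $\nabla z/|\nabla z|$ are $N$ orthonormal vectors in $\R^{N+1}$. We have $D^2z\,\tau=D^2u\,\tau/f$ and $D^2z\,\nabla z=-\nabla(P/f^2)$. The remaining entry of $D^2z$ is controlled by the trace, which is $O(P)$ by \eqref{zeq}.

(4) If $x'$ lies on such a segment, then $\int_{B_{L+1}(x')}Pf\ge c(L)$. Otherwise a limit of translates of $u$ would contain a $2$-segment and have $P=0$ on an open set. By analyticity $P\equiv0$, so $z$ is harmonic with $|\nabla z|=1$, hence affine. Such a solution has no $2$-segment. Now use (1).
\end{proof}

\subsection{Approximation by minimal graphs}
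Fix a smooth function $\kappa\ge0$ supported in $(-\frac12,\frac12)$, with $\kappa(0)>0$ and $\int\kappa=1$. Given $\Lambda\ge1$, $R\ge1$ and orthonormal coordinates with any origin, we set
$$D_s=\{|y|<sR\},\qquad\cC_s=D_s\times(-2\Lambda R,2\Lambda R).$$
A \emph{transition} is a vertical interval on which $u$ runs strictly monotonically from $\mp1/2$ to $\pm1/2$. A function $\ell(y)$ is called minimal if $\dv\cA(\nabla\ell)=0$, where $\cA(a)=a/\sqrt{1+|a|^2}$.

\begin{proposition}\label{step}
There is $C=C(u,\Lambda)$ with the following property. Let $\frac12\le s-\delta<s\le1$ and $1\le h\le R$, and assume that
$$\bar\omega:=C\delta^{-C}\omega^{1/(2N)}\le\tfrac12,\qquad\text{where}\quad\omega:=(h/R)^{1/3}+h^{-1/3}.$$
Let $\ell$ be minimal in $D_s$, with $|\ell|\le\Lambda R$ and $|\nabla\ell|\le\Lambda$. Assume that $|t-\ell(y)|\le h$ on $Z\cap\cC_s$ and that $Z\cap\cC_{1/2}\ne\emptyset$. Then there are an integer $k\ge1$, minimal functions $\ell^\pm$ in $D_{s-\delta}$ and a set $G\subset D_{s-\delta}$ such that:
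\begin{enumerate}
\item $R^i|D^i(\ell^\pm-\ell)|\le C\delta^{-C}h$ for $i=0,1,2$, and $\ell^+-\ell^-\ge-\bar\omega h$;
\item $\ell^--\bar\omega h\le t\le\ell^++\bar\omega h$ on $Z\cap\cC_{s-\delta}$;
\item over each $y\in G$ the set $Z\cap\cC_s$ consists of exactly $k$ transitions, of which the lowest is within $\bar\omega h$ of $\ell^-(y)$ and the highest is within $\bar\omega h$ of $\ell^+(y)$;
\item $|D_{s-\delta}\setminus G|+\int_{\cC_{s-\delta}\cap\{y\notin G\}}\kappa(u)|u_t|\le\bar\omega R^N$;
\item the energy in $\cC_{s-\delta}\cap\{|t-\ell|<R/2\}$ differs by at most $\bar\omega R^N$ from $\sigma k$ times the area of the graph of $\ell$ over $D_{s-\delta}$.
\end{enumerate}
\end{proposition}

\begin{proof}
We write $X\pl Y$ for $X\le C\delta^{-C}Y$. The estimates hold on a finite decreasing sequence of discs between $D_s$ and $D_{s-\delta}$, with margins comparable to $\delta R$. Integrals in $x$ are taken over such a disc, in the region $|t-\ell|<R/2$. By \eqref{decay}, cutoffs in the variable $t$ and points of $Z$ outside $\cC_s$ produce errors of size $R^Ce^{-c\delta R}$, which we omit. Interior estimates give $|D^i\ell|\pl R^{1-i}$. Set $\tau=t-\ell(y)$ and $\nu=\nabla\tau/|\nabla\tau|$, so that $\dv\nu=0$.

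\medskip\noindent\emph{Step 1: tilt and height.}
We have $T:D\nu=-\nabla u\cdot D_{\nabla u}\nu$, and $D_{\nabla u}\nu$ is orthogonal to $\nu$. Also $|T(\nu,X)|\le|X|\sqrt{e\,T(\nu,\nu)}$ for every vector $X$. Hence $|T:D^2\tau|\pl R^{-1}\sqrt{e\,T(\nu,\nu)}$, and
\begin{equation}\label{sub}
T:D^2(\tau^2)\ge T(\nu,\nu)-C\delta^{-C}R^{-2}\tau^2e .
\end{equation}
Multiplying by a cutoff and using $\dv T=0$ twice, we get
\begin{equation}\label{cacc}
\int T(\nu,\nu)\pl R^{-2}\int\tau^2e\pl h^2R^{N-2}.
\end{equation}
By \eqref{sub}, $\Psi=\tau_+^2$ satisfies $T:D^2\Psi\ge-C\delta^{-C}R^{-2}\Psi e$. Test $\dv T=0$ in $B_r(x_0)$ with $\Psi\nabla F-F\nabla\Psi$, where $F=(|x-x_0|^2-r^2)/2$. This shows that $I(r)=\int_{B_r(x_0)}\Psi e$ satisfies $rI'\ge(N-C\delta^{-C}r^2R^{-2})I$. For $x_0\in Z$ we have $\int_{B_1(x_0)}e\ge c$, and therefore
\begin{equation}\label{mv}
\sup_Z\tau_+^2\pl1+R^{-N}\int\tau_+^2e .
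\end{equation}
This inequality, and its analogue for $\tau_-$, remain true if $\ell$ is replaced by another minimal function of bounded slope.

\medskip\noindent\emph{Step 2: the steep set.}
Let $c_0=\frac14(1+\Lambda^2)^{-1/2}$, so that $\nu_t\ge4c_0$, and let $\cT=Z\cap\{|z_t|\le2c_0\}$. We have
\begin{equation}\label{steep}
T(\nu,\nu)\ge cf^2\quad\text{wherever }|z_t|\le2c_0 .
\end{equation}
By \eqref{cacc}, $|\cT|\pl h^2R^{N-2}$. Since $T(\nu,\nu)$ is Lipschitz, the projection of $\cT$ to $\R^N$ obeys the same bound. We claim that
\begin{equation}\label{per}
\int_\cT|D^2z|\pl\omega hR^{N-2}.
\end{equation}

Let $\mu_0=(h/R)^{2/3}$, and cover $Z$ by balls of radius $\mu_0R$ whose doubles have bounded overlap. In each ball define $v$ and $\cK$ using as vertical direction the value of $\nu$ at the centre. For a suitable $\mu\pl\mu_0$ we then have $(v-\mu f)_+^2\le T(\nu,\nu)$ in the doubled ball. Summing Lemma \ref{basic}(2) over the balls gives
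$$\sum\int_{\{v>2\mu f\}}\cK\pl(\mu_0R)^{-2}h^2R^{N-2}+\mu_0R^{N-2}+1\pl\mu_0R^{N-2}.$$
By \eqref{steep}, at each point of $\cT$ either $v>2\mu f$ or $P\ge c$. So Lemma \ref{basic}(1), (3) and H\"older's inequality give
$$\int_\cT|D^2z|\pl|\cT|^{1/2}(\mu_0R^{N-2})^{1/2}+|\cT|^{1/3}(R^{N-2})^{2/3}+R^{N-2}.$$
This is \eqref{per}.

\medskip\noindent\emph{Step 3: counting the layers.}
Let $H$ be smooth, odd and nondecreasing, with $H=0$ on $[0,c_0]$ and $H=1$ on $[2c_0,\infty)$. Set
$$\vartheta=H(z_t),\qquad U(y,t)=\int_{-2\Lambda R}^t\vartheta\kappa(u)u_t\,dt',\qquad\cN(y)=U(y,2\Lambda R).$$
Then $U_t\ge0$. An integration by parts gives
$$\nabla U=\vartheta\kappa(u)\nabla u+(E,0),\qquad E=\int_{-2\Lambda R}^t\kappa(u)(u_t\nabla_y\vartheta-\vartheta_t\nabla_yu)\,dt'.$$
On each vertical line $\sup|E|+\int|E_t|\,dt\le E^*(y)$, where $E^*(y):=C\int 1_\cT|D^2z|\,dt$. By \eqref{per}, $\int E^*\pl\omega hR^{N-2}$.

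In particular $|\nabla\cN|\le E^*$. On a line which misses $\cT$, the set $Z$ consists of exactly $\cN(y)$ transitions, each of bounded length. By the Poincar\'e inequality there is therefore an integer $k$ with $\int|\cN-k|\pl hR^{N-1}$. Let $G_0$ be the set of lines which miss $\cT$ and have $\cN=k$. Its complement has measure $\pl hR^{N-1}$.

To prove (5), note that $e=\vartheta fu_t/\nu_t+O(\sqrt{e\,T(\nu,\nu)})$. The primitive of $f-\sigma\kappa$ vanishing at $u=\pm1$ is $O(f^2)$. Integrating by parts and using \eqref{steep}, we get $\int\vartheta fu_t\,dt=\sigma\cN+O(\int T(\nu,\nu)\,dt)$. Now (5) follows from \eqref{cacc}, with an error $\pl hR^{N-1}$. The two density bounds then give $1\le k\le C$.

\medskip\noindent\emph{Step 4: the heights almost solve the Jacobi equation.}
For $1\le j\le k$ fix a smooth $\pi_j\ge0$ supported in $(j-1,j)$, with $\int\pi_j=1$. Set
$$q_j(y)=\int\tau\,\pi_j(U)U_t\,dt,\qquad m_j(y)=\int\pi_j(U)U_t\,dt=\int_0^{\cN(y)}\pi_j .$$
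Then $|q_j|\le h$ and $|\nabla m_j|\le CE^*$. On $G_0$, $q_j$ differs by $O(1)$ from the values of $\tau$ on the $j$-th transition.

On the support of $U_t$ the slope $a=-\nabla_yu/u_t$ is bounded, and $U_t|a-\nabla\ell|^2\le CT(\nu,\nu)$. Since $\nabla_y(\pi_j(U)U_t)=\partial_t(\pi_j(U)\nabla_yU)$, we obtain
\begin{equation}\label{gradq}
\nabla q_j=\int\pi_j(U)U_t\,(a-\nabla\ell)\,dt+O(hE^*).
\end{equation}

Test $\dv T_t=0$ with $\varphi(y)\pi_j(U)|\vartheta|\kappa(u)/f$, where $\varphi$ has compact support. We use
$$T_t\cdot\nabla u=Pu_t,\qquad T_t\cdot\nabla U=\vartheta\kappa Pu_t-u_t\nabla_yu\cdot E,\qquad \int|\pi_j'(U)|U_t\,dt\le C.$$
They show that the terms in which $\varphi$ is not differentiated are bounded by $C\|\varphi\|_\infty(\int_ZP+\int E^*)$. The remaining term is $\int\pi_j(U)U_t|z_t|\,a\cdot\nabla\varphi$, and $|z_t|a=\cA(a)+O(P)$ by \eqref{zeq}.

Now expand $\cA(a)$ at $\nabla\ell$. Since $\ell$ is minimal, the term of order zero is $-\int\varphi\,\cA(\nabla\ell)\cdot\nabla m_j$. The term of order one is given by \eqref{gradq}, and the remainder is controlled by \eqref{cacc}. With $\mathcal L=\dv(D\cA(\nabla\ell)\nabla\,\cdot\,)$ we conclude that
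$$\Big|\int q_j\,\mathcal L\varphi\Big|\pl\omega hR^{N-2}\big(\|\varphi\|_\infty+R\|\nabla\varphi\|_\infty\big).$$
Thus $\mathcal Lq_j=\mu_1+\dv\mu_2$, for measures with $R^2\|\mu_1\|+R\|\mu_2\|\pl\omega hR^N$. Solve this equation with zero boundary values on a disc, by duality with the $C^1$ estimate for bounded right-hand sides, and subtract the solution from $q_j$. We obtain $\tilde q_j$ with
\begin{equation}\label{L1}
\mathcal L\tilde q_j=0,\qquad\int|q_j-\tilde q_j|\pl\omega hR^N .
\end{equation}
Interior estimates give $R^i|D^i\tilde q_j|\pl h$. By the implicit function theorem there are minimal functions $\ell^-$ and $\ell^+$ which differ from $\ell+\tilde q_1$ and $\ell+\tilde q_k$ by $\pl h^2/R$, in the scaled $C^2$ norm.

\medskip\noindent\emph{Step 5: conclusion.}
Let $G$ be the subset of $G_0$ where $|q_j-\tilde q_j|\le\sqrt\omega\,h$ for all $j$. Its complement has measure $\pl\sqrt\omega R^N$. This gives (3). It also gives (4), because $\kappa(u)|u_t|\le U_t+CT(\nu,\nu)$. Every point is within a distance $\pl\omega^{1/(2N)}R$ of $G$, so (3) and the gradient bound give the last assertion in (1).

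To prove (2), let $\Psi=(t-\ell^+)_+^2$. Every $x\in Z$ satisfies $\int_{B_2(x)}(U_t+T(\nu,\nu))\ge c$. Indeed, if $T(\nu,\nu)$ is small in $B_2(x)$, then $\nabla z$ is close to $\pm\nu$ there. By \eqref{decay} it follows that
$$\int\Psi e\le C\int_{Z+B_2}(\Psi+1)\big(U_t+T(\nu,\nu)\big).$$
On $Z+B_2$ we have $\Psi\pl h^2$. So the term with $T(\nu,\nu)$ is $\pl h^4R^{N-2}$, and the lines outside $G_0$ contribute $\pl h^3R^{N-1}$. Over $G_0$ we have $\Psi\pl h|q_k-\tilde q_k|+1+h^4/R^2$ on $Z$. By \eqref{L1} the total is $\pl\omega h^2R^N$. Now \eqref{mv}, applied with $\ell^+$, gives the upper bound in (2). The lower bound is proved in the same way.
\end{proof}

\subsection{A positive Jacobi field}
Let $k\bC$ be the blow-down of $u$ along $R_m$. A \emph{chart} is a cylinder $\cC_1$ of some radius $r$, in some orthonormal coordinates, such that in a slightly larger cylinder $\bC$ is the graph of a smooth function $\ell$ with $\ell(0)=0$ and $|\nabla\ell|\le\Lambda-1$. A regular point has a chart with any non-tangent direction as the vertical one.

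Proposition \ref{step} applies in the dilated cylinder $R_m\cC_1$, with $h\to\infty$ and $h=o(R_m)$. By (5), the integer it provides is the multiplicity $k$. Let $w_m(y)$ be the diameter of the intersection of $Z\cap R_m\cC_1$ with the vertical line over $R_my$.

\begin{proposition}\label{jacobi}
Let $k\ge2$. Along a subsequence, there are numbers $h_m\to\infty$ with $h_m=o(R_m)$, and a positive solution $\fj$ of $\Delta_\bC\fj+|A_\bC|^2\fj=0$ on $\reg\bC$, such that in every chart
$$w_m/h_m\to\fj/|\nu_t|\quad\text{in measure on }D_{1/2}.$$
Here $\nu$ is the unit normal of $\bC$.
\end{proposition}
\begin{proof}
Fix a chart, let $R=rR_m$, and let $S$ be the median of $w_m$ on $D_{1/2}$. Then $S=o(R)$. Moreover $S\to\infty$, by Proposition \ref{step}(3) and Lemma \ref{basic}(4). From now on we work in the dilated cylinder.

We first show that, for a constant $K$, there is a minimal function $\ell$ in $D_{3/4}$ with
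\begin{equation}\label{thick}
|t-\ell|\le KS\quad\text{on }Z\cap\cC_{3/4}.
\end{equation}
Suppose that $(s,\ell,h)$ is as in Proposition \ref{step}, with $s\ge3/4$ and $KS\le h=o(R)$. Apply that proposition with
$$\delta=(h/R)^\theta+(S/h)^\theta,$$
where $\theta>0$ is small. Some point of $G\cap D_{1/2}$ has thickness at most $S$, and there $\ell^+-\ell^-\le S+2\bar\omega h$. The nonnegative function $\ell^+-\ell^-+\bar\omega h$ solves a uniformly elliptic equation in divergence form. By the Harnack inequality and (2),
$$|t-\ell^-|\le C\delta^{-C}(S+\bar\omega h)\quad\text{on }Z\cap\cC_{s-2\delta}.$$
Now $S/h$, $h/R$ and $1/h$ are at most $\delta^{1/\theta}$. Choose first $\theta$ small and then $K$ large. For large $m$, the right-hand side is then at most $h/2$, and $|\ell^--\ell|/R+|\nabla(\ell^--\ell)|\le\delta$.

So we may replace $(s,\ell,h)$ by $(s-2\delta,\ell^-,h/2)$, and repeat as long as $h\ge KS$. The sum of the numbers $\delta$ is at most $C K^{-\theta}+o(1)$. Hence $s$ stays above $3/4$ and the bounds on $\ell$ are preserved. This proves \eqref{thick}.

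Apply Proposition \ref{step} once more, with $h=KS$ and $\delta$ fixed. Now $\bar\omega\to0$. After rescaling, $(\ell^+-\ell^-)/S$ subconverges smoothly to a nonnegative solution of the linearised minimal surface equation. By (2), (3) and (4), this is also the limit in measure of $w_m/S$. It has median $1$, so it is positive. Its product with $|\nu_t|$ is a positive Jacobi field, namely the limit of the distance between the graphs $\Sigma^\pm_m$ of $\ell^\pm$, divided by $S$.

Let a second chart overlap the first one. In a small cylinder of the overlap, with the vertical direction of the second chart, apply Proposition \ref{step} with the reference graph $\Sigma_m^-$ and $h=CS$. By (1), (2) and (3), used in both directions, the two new graphs are at distance $o(S)$ from $\Sigma_m^\pm$, possibly in the reverse order. So the thickness in the second direction, divided by $S$, gives the same Jacobi field there. In particular the medians of the two charts are comparable. Since $\reg\bC$ is connected, we can take for $h_m$ the median in one fixed chart and conclude by a diagonal argument.
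\end{proof}

\section{Construction of solutions}

In this section we assume \eqref{dim} and construct the solutions of point (2) of Theorem \ref{main}. We use the notation of Section 2. Constants are independent of $\eps$, and all functions are radial in $y$.

\subsection{The approximate solution}
Let $\mathcal H$ be the set of the functions $h\in C^2(\R^N,\R^k)$ such that, for all $y$,
$$|h|+\rho|\nabla h|+\rho^2|D^2h|+\rho^2[\Delta h]_{C^{0,1/2}(B_1(y))}\le\rho^{-\gamma}.$$
For $h\in\mathcal H$ set $t_j=t^0_j+h_j$, $g_j=g(t-t_j(y))$, $\iota_j=(-1)^{j-1}$ and
$$U=\sum_{j=1}^k\iota_jg_j-\frac{1+(-1)^k}2 .$$
The interactions $\mathsf e_j=\exp(-\sqrt2(t_{j+1}-t_j))$, $1\le j<k$, are comparable to $\rho^{-2}$. We set $\mathsf e_0=\mathsf e_k=0$.

Let $\lambda=\sqrt2/4$. For functions of $(y,s)\in\R^N\times\R$ define
$$\|\phi\|_i=\sup_{(y,s)}\rho(y)^{5/3}e^{\lambda|s|}\|\phi\|_{C^{i,1/2}(B_1(y,s))},\qquad i=0,2 .$$
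We look for a solution of the form
\begin{equation}\label{ansatz}
u=U+\sum_{j=1}^k\phi_j(y,t-t_j(y)),\qquad\|\phi_j\|_2\le1 .
\end{equation}

\subsection{A gluing procedure}
Let $\chi_1,\dots,\chi_k$ be a partition of unity which passes from $\chi_j$ to $\chi_{j+1}$, through a fixed smooth profile, within distance $1$ of $t=(t_j+t_{j+1})/2$. Set $L_0=-\Delta_y-\partial_s^2+W''(g(s))$. The function \eqref{ansatz} solves \eqref{AC} if $L_0\phi_j+E_j=0$ for every $j$, where, in the variable $s=t-t_j$,
\begin{align*}
E_j&=\iota_j\big(\Delta t_j\,g'-|\nabla t_j|^2g''\big)+\big(\Delta t_j\,\partial_s+2\nabla t_j\cdot\nabla_y\partial_s-|\nabla t_j|^2\partial_s^2\big)\phi_j+\chi_jI,\\
I&=W'(u)-\sum_i\iota_iW'(g_i)-\sum_iW''(g_i)\phi_i .
\end{align*}

\begin{lemma}\label{err}
We have $\|E_j\|_0\le C\eps^{1/12}$. Moreover, in $C^{0,1/2}(B_1(y))$,
$$\iota_j\int_\R E_jg'\,ds=\sigma\Delta t_j-16(\mathsf e_{j-1}-\mathsf e_j)+O(\rho^{-13/6}).$$
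\end{lemma}
\begin{proof}
The first group in $E_j$ is $O(\rho^{-2}e^{-\lambda|s|})$, and $\int g''g'=0$. The second group is $O(\rho^{-8/3}e^{-\lambda|s|})$.

On the support of $\chi_j$ write $U=\iota_jg_j+r_j$. Then $|r_j|\le C\sum_{i\neq j}e^{-\sqrt2|t-t_i|}\le C\rho^{-1}$. The part of $I$ which does not contain the $\phi_i$ is
$$I_0=(W''(g_j)-2)r_j+O(r_j^2).$$
It is $O(\rho^{-2})$ and decays at the rate $\sqrt2$ outside the extreme layers. Since $e^{\lambda(t_{j+1}-t_j)/2}\le C\rho^{1/4}$, we get $|\chi_jI_0|\le C\rho^{-7/4}e^{-\lambda|s|}$. The leading part of $r_j$ is $-2\iota_j(\mathsf e_je^{\sqrt2s}-\mathsf e_{j-1}e^{-\sqrt2s})$, and
\begin{equation}\label{eight}
\int_\R(W''(g)-2)g'e^{\pm\sqrt2s}\,ds=\int_\R(g'''-2g')e^{\sqrt2s}\,ds=-8 .
\end{equation}
Hence $\int\chi_jI_0g'\,ds=16\iota_j(\mathsf e_j-\mathsf e_{j-1})+O(\rho^{-3})$.

The rest of $I$ is $\sum_i(W''(U)-W''(g_i))\phi_i$ plus quadratic terms. On the support of $\chi_j$, the coefficient of $\phi_j$ is $O(\rho^{-1})$. For $i\ne j$ the coefficient of $\phi_i$ is $O(e^{-\sqrt2|s|})$, while $|\phi_i|\le C\rho^{-5/3-1/2}e^{\lambda|s|}$. So all these terms are $O(\rho^{-13/6}e^{-\lambda|s|})$. The H\"older seminorms obey the same bounds.
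\end{proof}

\subsection{The Lyapunov-Schmidt reduction}
The following lemma is standard, see \cite{DKW,AKR}. We recall the argument.

\begin{lemma}\label{model}
Let $\eps$ be small, $\|E\|_0<\infty$, and $\int Eg'\,ds=0$ for all $y$. There is a unique $\phi=L_0^{-1}E$ with $\|\phi\|_2<\infty$, $L_0\phi=E$ and $\int\phi g'\,ds=0$ for all $y$. It satisfies $\|\phi\|_2\le C\|E\|_0$.
\end{lemma}
\begin{proof}
The functions orthogonal to $g'$ on every line form an invariant subspace of $L^2$, on which $L_0\ge3/2$. This solves the problem when $E$ has compact support in $y$. Testing with $e^{-|y-y_0|}\phi$ gives
$$\int e^{-|y-y_0|}\phi^2\le C\int e^{-|y-y_0|}E^2\le C\rho(y_0)^{-10/3}\|E\|_0^2 .$$
This yields uniqueness, and existence in general by approximation. Local estimates give $|\phi|\le C\rho^{-5/3}\|E\|_0$. Finally $\rho^{-5/3}e^{-\lambda|s|}$ is a barrier in the region where $W''(g)\ge1$, and the Schauder estimates conclude the proof.
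\end{proof}

Let $\mathcal X$ be the set of the $(h,\phi)$ with $h\in\mathcal H$ and $\|\phi_j\|_2\le1$ for all $j$. It is convex, and compact in the topology of $C^2_{loc}$. Set $c_j=\sigma^{-1}\int E_jg'\,ds$, and define
$$\tilde\phi_j=-L_0^{-1}(E_j-c_jg'),\qquad\tilde h=\mathbf R\big(\Delta h+V_\eps\mathbf Mh-(\iota_jc_j)_j\big).$$
By Lemmas \ref{err} and \ref{model}, $\|\tilde\phi_j\|_2\le C\eps^{1/12}$. Since $t^0$ solves \eqref{toda}, Lemma \ref{err} shows that the argument of $\mathbf R$ is
$$O(\rho^{-2-2\gamma}+\rho^{-13/6})=O(\eps^\gamma\rho^{-2-\gamma})$$
in $C^{0,1/2}(B_1(y))$. By Lemma \ref{lin} and the equation for $\tilde h$, we get $\tilde h\in\mathcal H$ if $\eps$ is small.

So $(h,\phi)\mapsto(\tilde h,\tilde\phi)$ maps $\mathcal X$ into itself. It is continuous, by dominated convergence and the uniqueness in Lemma \ref{model}. The Schauder-Tychonoff theorem gives a fixed point, and at a fixed point $c_j=0$ for all $j$. Therefore \eqref{ansatz} is a bounded solution $u_\eps$ of \eqref{AC}.

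By \eqref{ansatz}, its zero set consists of $k$ entire graphs, close to those of the $t_j=O(\log\rho)$. The energy of a vertical line tends to $k\sigma$ as $|y|\to\infty$. Hence (H1) holds, and the blow-down is $\{t=0\}$ with multiplicity $k$.

\section{Morse index}

We first prove that $u_\eps$ is stable, which completes point (2) of Theorem \ref{main}. From Subsection \ref{s:cone} on, $u$ is an arbitrary nonconstant bounded solution satisfying (H1) and (H2), and we prove point (1).

\subsection{Stability of the solutions $u_\eps$}
Let $u=u_\eps$ and $\psi_j=g'(t-t_j(y))$, and let $\langle\cdot,\cdot\rangle$ be the scalar product of $L^2(dt)$. A test function can be written as
$$\xi=\sum_j\eta_j(y)\psi_j+\xi^\perp,\qquad\langle\xi^\perp,\psi_j\rangle=0\quad\text{for all }j\text{ and }y.$$
We write $\mathcal E$ for any quantity bounded by $C\int\rho^{-\gamma}(|\nabla\eta|^2+\rho^{-2}|\eta|^2)$.

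The layers are far apart. So the spectral gap of $-\partial_s^2+W''(g)$ and a partition of unity in $t$ give $\Q_u(\xi^\perp)\ge c\int(\xi^\perp)^2$. Next,
$$L_u\psi_j=(W''(u)-W''(g_j))\psi_j-|\nabla t_j|^2g'''+\Delta t_j\,g''$$
has norm $O(\rho^{-5/3})$ in $L^2(dt)$. The mixed terms in $\Q_u(\xi)$ are $2\int\xi^\perp(\eta_jL_u\psi_j-2\nabla\eta_j\cdot\nabla_y\psi_j)$. They are bounded by $c\int(\xi^\perp)^2+\mathcal E$. Therefore, with $M_{ij}=\langle L_u\psi_j,\psi_i\rangle$,
$$\Q_u(\xi)\ge\sigma\int|\nabla\eta|^2+\sum_{i,j}\int M_{ij}\eta_i\eta_j-\mathcal E .$$
Here we used that $\langle\psi_i,\psi_j\rangle=\sigma\delta_{ij}+O(\rho^{-1})$ and $\langle\nabla_y\psi_i,\psi_j\rangle=O(\rho^{-2})$.

If $|i-j|\ge2$, then $M_{ij}=O(\rho^{-3})$. If $|i-j|=1$, then $M_{ij}=\langle(W''(g_i)-2)\psi_j,\psi_i\rangle+O(\rho^{-3})$, and $\psi_j$ is asymptotic to $2\sqrt2e^{-\sqrt2|t-t_j|}$. By \eqref{eight} and \eqref{t0}, both $M_{j,j+1}$ and $M_{j+1,j}$ equal
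$$-16\sqrt2\,\mathsf e_j+O(\rho^{-3})=-\sigma j(k-j)V_\eps+O(\rho^{-2-\gamma}).$$

The diagonal entries are determined by $L_uu_t=0$. Testing this equation with $\eta_j^2\psi_j$ gives
$$\int\eta_j^2\langle L_u\psi_j,u_t\rangle=\int\nabla(\eta_j^2)\cdot\big(\langle u_t,\nabla_y\psi_j\rangle-\langle\nabla_yu_t,\psi_j\rangle\big).$$
Since $u_t=\sum\iota_i\psi_i+\partial_t(u-U)$, the last bracket is $O(\rho^{-5/3})$, and $\langle L_u\psi_j,u_t\rangle=\sum_i\iota_iM_{ij}+O(\rho^{-10/3})$. Hence $\int M_{jj}\eta_j^2=\int(M_{j-1,j}+M_{j+1,j})\eta_j^2+\mathcal E$. Altogether,
$$\Q_u(\xi)\ge\sigma\int\Big(|\nabla\eta|^2-V_\eps\sum_jj(k-j)(\eta_j+\eta_{j+1})^2\Big)-\mathcal E .$$
By Lemmas \ref{alg} and \ref{hardy}, this is nonnegative if $\eps$ is small. \qed

\subsection{The cone is a hyperplane}\label{s:cone}
By (H1) the multiplicities of the blow-downs of $u$ are bounded. Let $k$ be the largest one, and assume $k\ge2$. We show that some blow-down is a hyperplane with multiplicity $k$, and then that it is the only blow-down.

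\begin{lemma}\label{jdecay}
Let $\bC$ be the support of a blow-down, and assume it is not a hyperplane. Let $\fj$ be a positive Jacobi field on $\reg\bC$ and $K\subset\reg\bC$ a compact set. Then $\liminf_{\lambda\to\infty}\max_{\lambda K}\fj=0$.
\end{lemma}
\begin{proof}
Let $\Gamma$ be the regular part of the link. Its second fundamental form is not identically zero, and the singular set of the link has zero capacity. So on some smooth compact domain of $\Gamma$ the first Dirichlet eigenvalue of $-\Delta_\Gamma-|A_\Gamma|^2$ is a negative number $-\mu$. Let $\varphi_0\geq0$ be the eigenfunction.

The positive function $I(s)=\int\fj(e^s\theta)\varphi_0(\theta)\,d\theta$ satisfies $I''+(N-2)I'+\mu I\le0$. If $I\ge c>0$ for large $s$, then $I'+(N-2)I\to-\infty$, which is impossible. So $\liminf I=0$. The Harnack inequality on $\reg\bC$ is invariant under dilations, and gives the conclusion.
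\end{proof}

\begin{proposition}
Some blow-down of $u$ is a hyperplane with multiplicity $k$.
\end{proposition}
\begin{proof}
Let $S_i(L)$ be the union of the $k$-segments of length at most $L$ which are parallel to the $i$-th coordinate axis. Let $\omega_N$ be the volume of the unit ball of $\R^N$, and set
$$L(R)=\inf\Big\{L:\ \sum_{i=1}^{N+1}\int_{S_i(L)\cap B_R}\kappa(u)|\partial_iu|\ge\frac{\omega_NR^N}{\sqrt{N+1}}\Big\}\in(0,\infty].$$
By Lemma \ref{basic}(4), $L(R)\to\infty$. We need two further properties.

\smallskip
(a) \emph{Let $k\bC$ be the blow-down along $R_m$, with $h_m$ and $\fj$ as in Proposition \ref{jacobi}. Let $K\subset\reg\bC\cap B_1$ be compact, with area larger than $\omega_N/2$. Then, for every $\lambda>0$,}
$$\limsup_{m\to\infty}L(\lambda R_m)/h_m\le\sqrt{N+1}\,\max_{\lambda K}\fj .$$
Such a set $K$ exists, since the area of $\bC\cap B_1$ is at least $\omega_N$. To prove (a), divide $\lambda K$ into finitely many pieces, each lying in a chart whose vertical direction is a coordinate axis with $|\nu_i|\ge(N+1)^{-1/2}$. Almost all the lines over a piece contain a $k$-segment whose length is the thickness $w_m$. On each of these segments $\int\kappa(u)|\partial_iu|=k\ge2$. Now use Proposition \ref{jacobi}.

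\smallskip
(b) \emph{Let $k'\bC$ be the blow-down along $R_m$, and assume that $L(R_m)=o(R_m)$. Then $k'=k$ and $\liminf L(R_m)/h_m>0$.}

For an open set $O\subset B_2$, varifold convergence gives
$$\limsup_{m\to\infty}R_m^{-N}\int_{R_mO}\kappa(u)|\partial_iu|\le C\Big(\int_{\bC\cap\overline O}\nu_i^2\Big)^{1/2}.$$
This is as small as we wish if $O$ is a small neighbourhood of the set of points of $\bC\cap\overline{B_1}$ which are singular or have $\nu_i=0$. The rest of $\bC\cap\overline{B_1}$ is covered by finitely many charts in the $i$-th direction. In these charts the lines outside $G$ are negligible, by Proposition \ref{step}(4).

Hence, in one chart, a definite fraction of the lines in $G$ contains a $k$-segment of length at most $2L(R_m)$. These lines have exactly $k'$ transitions. So $k'\ge k$, and $k'=k$ by maximality. It follows that $w_m\le2L(R_m)$ on these lines, and Proposition \ref{jacobi} gives (b).

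\smallskip
Now take $R_m$ along which the blow-down has multiplicity $k$. By (a), $L(R_m)=o(R_m)$. Choose $R_m'\ge R_m$ with
$$L(R'_m)\le2\inf_{R\ge R_m}L(R).$$
Then $L(R_m')=o(R_m')$. By (b), along a subsequence the blow-down is $k\bC'$ and $L(R'_m)\ge ch'_m$. If $\bC'$ were not a hyperplane, (a) and Lemma \ref{jdecay} would give $\lambda>1$ with $L(\lambda R_m')<L(R_m')/2$ for large $m$. This contradicts the choice of $R_m'$.
\end{proof}

\begin{proposition}\label{height}
This hyperplane is the only blow-down of $u$. If it is $\{t=0\}$, then for every $\alpha\in(0,1)$
\begin{equation}\label{hb}
|t|\le C_\alpha(1+|y|)^\alpha\quad\text{on }Z .
\end{equation}
\end{proposition}
\begin{proof}
We may assume that $0\in Z$. Set $\fh(R)=1+\inf_\Pi\sup_{x\in Z\cap B_R}\dist(x,\Pi)$, where $\Pi$ runs over the affine hyperplanes. We claim that there are $M>1$, $\delta_0>0$ and $H_0$ with the following property: if $\fh(MR)\le\delta_0R$ and $\fh(R)\ge H_0$, then
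\begin{equation}\label{three}
\fh(R)\le M^\alpha\fh(R/M)\qquad\text{or}\qquad\fh(MR)\ge M^{3/2}\fh(R).
\end{equation}

Suppose that both inequalities fail. Take coordinates in which the best hyperplane at scale $MR$ is horizontal. Apply Proposition \ref{step} with radius $MR/10$, $\ell=0$, $h=2M^{3/2}\fh(R)$ and $\delta=1/2$. For fixed $M$, the number $\bar\omega$ is as small as we wish if $\delta_0$ is small and $H_0$ is large.

Most lines over $\{|y|<R/(2M)\}$ belong to $G$, and they meet $Z$ inside $B_{R/M}$. So the best hyperplane at scale $R/M$ is almost horizontal. On these lines the thickness of $Z$ is then at most $C\fh(R/M)\le CM^{-\alpha}\fh(R)$. By the Harnack inequality,
$$\ell^+-\ell^-\le C(M^{-\alpha}\fh(R)+\bar\omega h)\quad\text{for }|y|<R .$$
Also $|D^2\ell^-|\le CM^{-1/2}\fh(R)R^{-2}$. Comparing $Z$ with the tangent plane of $\ell^-$ at the origin, we get
$$\fh(R)\le1+C(M^{-\alpha}+M^{-1/2}+\bar\omega M^{3/2})\fh(R).$$
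This is absurd if we choose first $M$, and then $\delta_0$ and $H_0$. The claim follows.

We know that $\liminf\fh(R)/R=0$. Since all blow-downs are cones, $\fh(MR)/(MR)-\fh(R)/R\to0$. If $\fh(R)/R$ did not tend to zero, it would therefore tend to some $\delta_1\in(0,\delta_0/M)$ along a sequence. Along this sequence $\fh(MR)/\fh(R)$ and $\fh(R)/\fh(R/M)$ both tend to $M$, contradicting \eqref{three}. So $\fh(R)=o(R)$.

Suppose that the first inequality in \eqref{three} fails at some large $R$ with $\fh(R)\ge H_0$. Then the second one holds at $R$, and by induction at $MR,M^2R,\dots$, which contradicts $\fh(R)=o(R)$. Hence $\fh(R)\le CR^\alpha$.

All blow-downs are now hyperplanes, so $Z\cap B_R$ is $o(R)$-dense in the best hyperplane. Thus the best hyperplanes at scales $R$ and $2R$ make an angle $O(R^{\alpha-1})$. Summing over dyadic scales gives \eqref{hb}. The multiplicity is determined by $\lim R^{-N}\int_{B_R}e$, so the blow-down is unique.
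\end{proof}

\subsection{Good vertical lines}
Let $\mathsf A_R=\{R\le|y|\le2R\}\subset\R^N$. By \eqref{hb}, \eqref{cacc} and Lemma \ref{basic}(2) with $\mu=0$, for large $R$
\begin{equation}\label{small}
\int_{\mathsf A_R\times\R}T_{tt}\le CR^{N-2+2\alpha},\qquad\int_{\mathsf A_R\times\R}\cK\le CR^{N-4+2\alpha}.
\end{equation}
Define $\beta>0$ by $30\beta\,(N+20(N+2))=1/2$. Fix $\alpha<\beta/4$ and $\eta\in(0,1/4)$; constants may depend on both. We call $y$ \emph{good} if
$$P+|\nabla P|+|\nabla_yu|\le|y|^{-\beta}\quad\text{at all }(y',t)\text{ with }|y'-y|\le|y|^\beta\text{ and }|u(y',t)|\le1-\eta .$$

\begin{lemma}\label{good}
For large $R$, the points of $\mathsf A_R$ within distance $2$ of a point which is not good form a set of measure at most $CR^{N-3}$.
\end{lemma}
\begin{proof}
Let $r=R^{30\beta}$. By \eqref{small} and a covering argument, all $y_0\in\mathsf A_R$ outside a set of measure $Cr^{N+20(N+2)}R^{N-4+2\alpha}\le CR^{N-3}$ satisfy
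$$\int_{\{|y-y_0|<10r\}}\cK\le r^{-20(N+2)}.$$
We show that all points within distance $2$ of such a $y_0$ are good. The function $v^2\cK$ is a nonnegative polynomial in the derivatives of $u$, so it is Lipschitz. Hence
\begin{equation}\label{tiny}
v\sqrt\cK\le Cr^{-10}\quad\text{for }|y-y_0|<9r .
\end{equation}

\smallskip\noindent\emph{Step 1: if $|u|\le1-\eta$ and $|y-y_0|<2r$, then $P\le Cr^{-1/3}$.}
Let $x_0$ be such a point, and suppose that $p=P(x_0)\ge1/r$. Let $\mathsf D$ be the horizontal disc of radius $r$ centred at $x_0$. Call $x\in\mathsf D$ active if $v\ge r^{-4}$ somewhere in $\overline{B_{cp}(x)}$, where $c$ is small. Since $L_u\nabla_yu=0$, at an inactive point $|\nabla\nabla_yu|\le Cr^{-3}$. So the horizontal derivatives of $u$ and $P$ are $O(r^{-3})$ there.

If no point is active, then $P\ge p/2$ on $\mathsf D$. Otherwise consider the active point nearest to $x_0$. Near it there is a point $x_1$ with $v(x_1)\ge r^{-4}$, $P(x_1)\ge p/2$ and $|u(x_1)|\le1-\eta/2$. Let $S$ be the level set of $u$ through $x_1$ in the horizontal hyperplane containing $x_1$. As long as $v\ge r^{-4}/2$, the derivative of $\nabla u$ along $S$ is at most $\sqrt\cK\le Cr^{-6}$, by \eqref{tiny}. So $\nabla u$ varies by at most $Cr^{-5}$ within intrinsic distance $2r$ of $x_1$. Thus $S$ contains a graph of small slope over an $(N-1)$-dimensional disc of radius $r$, on which $P\ge p/4$.

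In both cases $Pf\ge cp$ on a subset of $B_{4r}(x_0)$ of volume at least $cp^2r^{N-1}$. By Lemma \ref{basic}(1), $p^3r^{N-1}\le Cr^{N-2}$, as claimed. Since $P\ge0$ has bounded Hessian, we also get $|\nabla P|\le C\sqrt P\le Cr^{-1/6}$.

\smallskip\noindent\emph{Step 2: if $|u|\le1-\eta$ and $|y-y_0|<r$, then $|\nabla_yz|\le r^{-1/24}$.}
Suppose that this fails at some point. From there, follow the curve of steepest ascent of $t$ on the level set of $u$. As long as $|\nabla_yz|\ge r^{-1/24}/2$, we have $|D^2z|\le Cr^{-1/6}$, by Step 1, \eqref{tiny} and Lemma \ref{basic}(3). So this lower bound persists for a length $cr^{1/6-1/24}$, and $t$ increases by at least $cr^{1/12}=cR^{5\beta/2}$. The curve stays at a bounded distance from $Z$, by \eqref{decay}. This contradicts \eqref{hb}.

Since $r^{-1/24}=R^{-5\beta/4}$, the lemma follows.
\end{proof}

\subsection{Proof of inequality (\ref{dim})}
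We use a large parameter $L$. The symbol $O(1)$ denotes quantities bounded independently of $L$.

\medskip\noindent\emph{Step 1: the layers.}
Over a good point with $|y|$ large, the set $\{|u|\le1-\eta\}$ is a finite union of intervals, on each of which $u$ is strictly monotone. We call them layers. Their number is locally constant. By Proposition \ref{step} it equals $k$ outside a subset of $\mathsf A_R$ of measure $o(R^N)$.

By Lemma \ref{good} there is therefore a smooth function $\zeta:\R^N\to[0,1]$ with bounded gradient, vanishing in a large ball and supported at good points with $k$ layers, such that
\begin{equation}\label{zeta}
|\{\nabla\zeta\ne0\}\cap\mathsf A_R|\le CR^{N-3},\qquad|\{\zeta\ne1\}\cap\mathsf A_R|=o(R^N).
\end{equation}
On $\supp\zeta$ let $t_1<\dots<t_k$ be the zeros of $u(y,\cdot)$, and let $\iota_j$ be the sign of $u_t$ on the $j$-th layer. We have $|t_j|\le C|y|^\alpha$ and $|\nabla t_j|\le1$. By \eqref{decay}, \eqref{hb} and the definition of good points, $f\le C\sum_je^{-c|t-t_j|}$. As $|y|\to\infty$, the translates of $u$ centred at $(y,t_j)$ converge locally smoothly to $\iota_jg(t)$.

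Set
$$\varphi=\big(|y|^{-\frac{N-2}2}-L^{-\frac{N-2}2}\big)_+,\qquad\psi=\varphi^2\zeta^2,\qquad X_j=\int\zeta^2t_j\,\Delta(\varphi^2)\,dy,$$
and $\ell_L=|\mathbb S^{N-1}|\log L$. For $0<|y|<L$,
$$\Delta(\varphi^2)=\tfrac12(N-2)^2L^{-\frac{N-2}2}|y|^{-\frac{N+2}2}.$$
This function is positive, and its integral is $(N-2)|\mathbb S^{N-1}|$.

\medskip\noindent\emph{Step 2: the gaps.}
Between $t_j$ and $t_{j+1}$ there is a point where $u_t=0$. Since $|\nabla z|\le1$, at this point $|z|\le(t_{j+1}-t_j)/2$, so that $f^2\ge ce^{-\sqrt2(t_{j+1}-t_j)}$. As $D^2z$ is bounded, $T_{tt}\ge cf^2$ on an interval of fixed length around it. Hence
$$e^{-\sqrt2(t_{j+1}-t_j)}\le C\int T_{tt}\,dt .$$
Use the elementary inequality $s\ge s_0-e^{\sqrt2(s_0-s)}$, with $s=t_{j+1}-t_j$ and $s_0=\sqrt2(1-\alpha)\log|y|$. By \eqref{small}, the exponential term has bounded mean on each $\mathsf A_R$. Together with \eqref{zeta}, this gives
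\begin{equation}\label{gap}
X_{j+1}-X_j\ge\big(\sqrt2(1-\alpha)(N-2)-o(1)\big)\ell_L .
\end{equation}

\medskip\noindent\emph{Step 3: the balance of forces.}
Let $w_1,\dots,w_k$ be smooth functions supported in $(-1+\eta,1-\eta)$. Let $\chi$ be a function on $\supp\zeta\times\R$ which equals a constant below the first layer, is constant between and above the layers, and satisfies $\nabla\chi=\iota_jw_j(u)\nabla u$ on the $j$-th layer. On that layer $\chi=\chi_j(u)$, and we extend $\chi_j$ to $[-1,1]$ by constants. Set $c_j=\int_{-1}^1\chi_jf\,du$. We claim that
\begin{equation}\label{force}
\sum_j\int_{\text{layer }j}\psi Pw_j(u)|u_t|=\sum_jc_jX_j+O(1).
\end{equation}

Testing $\dv T_t=0$ with $\psi\chi$ shows that the left-hand side equals $\int\chi u_t\nabla_yu\cdot\nabla\psi$. To compute it, let $\vartheta=H(z_t)$ be as in Section 4, with $\Lambda=1$. Define
$$\Omega(x)=\int_{u(x)}^{{\rm sign}\,u(x)}\chi_jf\,du,$$
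where $j$ is the layer containing $x$, or an adjacent one if $x$ lies outside the layers. The two possible choices agree. Then $|\Omega|\le Cf^2$, and $\nabla\Omega=-\chi f\nabla u$ away from the zeros of $u$. Moreover $\vartheta\Omega$ jumps by $c_j$ when $t$ crosses $t_j$ upwards.

By \eqref{steep}, and since $f^2-u_t^2\le2T_{tt}$, we have
$$|u_t-\vartheta f|\,|\nabla_yu|+|\Omega\nabla\vartheta|\le CT_{tt}.$$
So $\chi u_t\nabla_yu=-\nabla_y(\vartheta\Omega)+O(T_{tt})$ away from the zeros. With the bounded function $b(y)=\int\vartheta\Omega\,dt$, this gives
$$\int\chi u_t\nabla_yu\,dt=-\nabla\Big(\sum_jc_jt_j+b\Big)+O\Big(\int T_{tt}\,dt\Big).$$
Multiply by $\nabla\psi$ and integrate by parts. The terms containing $\nabla\zeta$ are $O(1)$, by \eqref{zeta}. So is $\int T_{tt}|\nabla\psi|$, by \eqref{small}, and so is $\int b\,\zeta^2\Delta(\varphi^2)$. This proves \eqref{force}.

Set $F_j=\sigma\sum_{i>j}X_i$ for $0\le j\le k$, so that $F_k=0$. Taking $\chi\equiv1$ in \eqref{force} gives $F_0=O(1)$. Hence, by \eqref{gap},
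\begin{equation}\label{F}
F_j=\frac\sigma k\sum_{i\le j<i'}(X_{i'}-X_i)+O(1)\ge\frac{\sigma}{\sqrt2}\,j(k-j)\big((1-\alpha)(N-2)-o(1)\big)\ell_L .
\end{equation}
Next take $\chi=0$ below the first layer. By Fubini's theorem,
\begin{equation}\label{Pi}
\sum_jc_jX_j=\sum_j\int_{-1}^1w_j\Pi_j\,du,\qquad\Pi_j(u)=F_j+X_j\Big|\int_u^{\iota_j}f\Big| .
\end{equation}
The function $\Pi_j$ is monotone, with $\Pi_j(-\iota_j)=F_{j-1}$ and $\Pi_j(\iota_j)=F_j$. Its derivative is a constant multiple of $f$.

\medskip\noindent\emph{Step 4: the test function.}
Let $a_j$ be the binomial coefficients of Lemma \ref{alg}. Put $a_0=a_{k+1}=0$ and $b_j=(a_j+a_{j+1})/2$. Fix smooth positive functions $A_j$ on $[-1,1]$, equal to $b_{j-1}$ where $\iota_ju\le-1/2$ and to $b_j$ where $\iota_ju\ge1/2$. On the $j$-th layer set
$$A=A_j(u),\qquad B=\iota_j(a_j-A).$$
Since $\iota_j(a_j-b_j)=\iota_{j+1}(a_{j+1}-b_j)$, the functions $A$ and $B$ extend by constants outside the layers. Define
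$$m=A+Bz_t,\qquad\xi_0=fm=Af+Bu_t,\qquad\xi=\varphi\zeta\,\xi_0 .$$
Between the layers $j$ and $j+1$, $m$ lies between $a_j$ and $a_{j+1}$. On the $j$-th layer $m=a_j+O(q)$, where $q=1-|z_t|$. There $P\le Cq$, $q\le CT_{tt}$ and $q\le C|y|^{-\beta}$. In particular $mA\ge0$ everywhere.

The function $\xi$ has compact support in $y$, decays exponentially in $t$ and vanishes near $\overline{B_{R_0}}$. By (H2),
\begin{equation}\label{Qxi}
0\le\Q_u(\xi)=\int|\nabla(\varphi\zeta)|^2\xi_0^2+\int\psi\,\xi_0L_u\xi_0 .
\end{equation}
By Step 1, $\int\xi_0^2\,dt\to\sigma|a|^2$ as $|y|\to\infty$. So, by \eqref{zeta}, the first integral is at most
\begin{equation}\label{first}
\Big(\frac{(N-2)^2}4\,\sigma|a|^2+o(1)\Big)\ell_L .
\end{equation}

For the second integral let $p=2P/f^2$, so that $\nabla z\cdot\nabla z_t=-p_t/2$ by \eqref{zeq}. Let $Y=\nabla A+z_t\nabla B$. It equals $q\nabla A$ on the layers and vanishes elsewhere. From \eqref{Lf} and $L_uu_t=0$ we obtain
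$$fL_u\xi_0=-2\sqrt2\,APf-\dv(f^2Y)-\tfrac12\iota_jf^3A_j'(u)\,p_t,$$
where the last term is present only on the $j$-th layer. We multiply by $\psi m$ and treat the three terms in turn.

In the first term we use $mA\ge0$ and $f\ge|u_t|$, and keep only the contribution of the layers. For this we use a cutoff $\chi_\eta(u)\in[0,1]$, supported in $|u|<1-\eta$ and equal to $1$ for $|u|\le1-2\eta$. In the second term we integrate by parts, noting that $\nabla m=Y+B\nabla z_t$ and $Y\cdot\nabla z_t=O(q|\nabla p|)$. In the third term we replace $m$ by $a_j$ and integrate by parts in $t$. The result is
\begin{equation}\label{second}
\int\psi\,\xi_0L_u\xi_0\le-\sum_j\int_{\text{layer }j}\psi Pw_j(u)|u_t|+C\int_{\text{layers}}q\big(\psi q+\psi|\nabla p|+|\nabla\psi|\big),
\end{equation}
with
$$w_j=a_j\Big(2\sqrt2\,\chi_\eta A_j-\frac{(f^3A_j')'}{f^2}\Big).$$
On the layers $q+|\nabla p|\le C|y|^{-\beta}$ and $q\le CT_{tt}$. Since $2\alpha<\beta$, the last integral in \eqref{second} is $O(1)$, by \eqref{small} and \eqref{zeta}.

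\medskip\noindent\emph{Step 5: conclusion.}
Since $f''=-\sqrt2$ and $\Pi_j'$ is a multiple of $f$, we have $(2\Pi_jf'-\Pi_j'f)'=-2\sqrt2\,\Pi_j$. Integrating by parts and using $f'(\pm1)=\mp\sqrt2$,
$$\int_{-1}^1\Pi_j\Big(2\sqrt2A_j-\frac{(f^3A_j')'}{f^2}\Big)du=-\Big[A_j\,(2\Pi_jf'-\Pi_j'f)\Big]_{-1}^1=2\sqrt2\,(b_{j-1}F_{j-1}+b_jF_j).$$
Inserting $\chi_\eta$ changes this by at most $C_k\eta(|F_{j-1}|+|F_j|)$, where $C_k$ does not depend on $\eta$. By \eqref{F}, $F_1,\dots,F_{k-1}$ are positive for large $L$. So \eqref{force} and \eqref{Pi} give
$$\sum_j\int_{\text{layer }j}\psi Pw_j(u)|u_t|\ge\sqrt2\,(1-C_k\eta)\sum_{j=1}^{k-1}(a_j+a_{j+1})^2F_j-O(1).$$

Take $\eta<1/C_k$. Combine the last inequality with \eqref{F}, \eqref{Qxi}, \eqref{first} and \eqref{second}, divide by $\sigma\ell_L$, and let $L\to\infty$. We get
$$\frac{(N-2)^2}4|a|^2\ge(1-C_k\eta)(1-\alpha)(N-2)\sum_{j=1}^{k-1}j(k-j)(a_j+a_{j+1})^2 .$$
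By Lemma \ref{alg} the sum equals $k(k-1)|a|^2$. Letting $\alpha,\eta\to0$ we obtain $N-2\ge4k(k-1)$. Together with Proposition \ref{height}, this proves point (1) of Theorem \ref{main}. \qed

\end{document}
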